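\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\hh}{\mathsf h}
\newcommand{\tm}{\mathsf t}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
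\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ngl}{\mathrm{negl}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\lps}{\ell^{(\mathrm{ps})}}
\renewcommand{\L}{\Lambda}

\begin{document}
\title{The ideal glass transition of randomly pinned spin plaquette models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spin plaquette models are short range ferromagnets without disorder which behave as glass formers and have no phase transition at positive temperature. We study the effect of freezing a random fraction $c$ of the spins of an equilibrium configuration. For the tetrahedral and the square pyramid model on $\Z^3$ we prove that at every low temperature this produces an ideal glass transition, as predicted by random first order transition theory. At a critical density $c_K$ the overlap jumps from almost $0$ to almost $1$, the configurational entropy has a kink, and the pinned system has uncountably many pure states. The point-to-set length diverges like $(c_K-c)^{-1}$. For the square and triangular plaquette models on $\Z^2$ we prove that there is no jump at any temperature.
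\end{abstract}
\maketitle

\section{Introduction}

One of the oldest open questions about glasses is whether the slowing down of a supercooled liquid announces a true thermodynamic transition (see \cite{BB} for a review). The \emph{random first order transition} (RFOT) theory \cite{KTW,BoB} says that it does. The entropy of the amorphous states available to the liquid should decrease until it vanishes at an ideal glass transition. There the overlap between two equilibrium configurations jumps, although the energy is continuous. At the same point the point-to-set length, the size of the largest cavity whose content is dictated by its boundary, diverges. This picture comes from mean field models, and its validity for short range systems in three dimensions is much debated.

Cammarota and Biroli \cite{CB} proposed to reach the transition by \emph{random pinning} rather than by cooling. One freezes a fraction $c$ of the degrees of freedom of an equilibrium configuration and lets the others fluctuate. They predicted an ideal glass transition at a density $c_K(T)$ in dimension $d\ge3$, with a point-to-set length of order $(c_K-c)^{-1}$, and no transition for $d\le 2$. Simulations of three dimensional liquids have been read both as supporting this prediction \cite{KB,OKIM} and as contradicting it \cite{CKD}.

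\emph{Plaquette models} \cite{NM} are natural candidates for a proof. Their plaquette variables are independent, so the free energy is analytic, and yet they display glassy dynamics and growing amorphous order. Jack and Berthier \cite{JB} studied random pinning in the two dimensional models and found a crossover. The closely related problem of coupled replicas was investigated in \cite{G,TJG,JG,BRTT}. In particular, Jack and Garrahan \cite{JG} gave numerical evidence of a transition in the three dimensional square pyramid model coupled to a quenched reference configuration. The rigorous literature concerns the unpinned models. Uniqueness of the Gibbs measure was proved for factorizable plaquettes in \cite{FS}. Chleboun, Faggionato, Martinelli and Toninelli \cite{CFMT} proved strong mixing for the square and triangular models at every temperature and estimated their mixing and cavity lengths. Relaxation times are studied in \cite{CS,BHM}; see also \cite{YLPK}.

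In this paper we prove the static predictions of \cite{CB} for the two standard three dimensional plaquette models, the tetrahedral and the square pyramid model. Our first result (Theorem \ref{thm:1}) establishes the jump of the overlap at every low temperature and locates it. It also shows that at $c_K$ the pinned system has uncountably many pure states. We then prove that the point-to-set length diverges with exponent $1$ and that the configurational entropy has a kink (Theorem \ref{thm:2}). Finally we show that the transition is absent for the two models of \cite{CFMT} (Theorem \ref{thm:3}). We know of no earlier proof of a random pinning transition in a finite dimensional short range model.

The proof has a local and a global part. The local part (Proposition \ref{prop:info}) is a sharp lower bound on the information needed to predict the spins. It shows that the overlap can only be close to $0$ or to $1$, and that interfaces between the two values have a positive cost. Its main step adapts the subsampling argument of Katz and Trevisan \cite{KT} and the conditioning argument of Montanari \cite{Mo}. It exploits the fact that the Sierpinski gaskets through a site are nearly disjoint, in the spirit of the sunflowers of \cite{AS}. The global part is a Peierls argument in the presence of disorder. We use the coarse graining of Fisher, Fr\"ohlich and Spencer \cite{FFS} and the idea of Ding and Zhuang \cite{DZ} of modifying the disorder inside a contour. No symmetry relates our two phases, so we resample the disorder instead of flipping it. The critical point is found by an induction on the volume, as in Pirogov--Sinai theory \cite{Z}.

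\section{Notation and Models}

\subsection{Notation}
We write Ising spins additively. A configuration is an element $\sigma$ of $\mathbb F_2^{\Z^d}$, and the spin at $x$ is $(-1)^{\sigma_x}$. Distances are measured in the $\ell_\infty$ norm, and $\partial A$ is the set of nearest neighbour edges joining $A$ to $A^c$. Entropy $H$, mutual information $I$ and relative entropy $D$ are in natural units, and $\hh(t)=-t\log t-(1-t)\log(1-t)$. The letters $C$ and $\kappa$ denote large and small positive absolute constants, which may change from line to line.

We use two standard facts. The \emph{entropy inequality} states that $D(\mathbb Q\|\Pb)\ge \E_{\mathbb Q}F-\log\E_{\Pb}e^F$. The \emph{bounded differences inequality} states that $\log\E e^{t(F-\E F)}\le t^2b^2N/8$ if $F$ is a function of $N$ independent variables, each of which can change it by at most $b$.

\subsection{Gibbs measures}
Fix a finite \emph{fundamental plaquette} $B_*\ni0$. The plaquette at $y$ is $y-B_*$ and its variable is $[\sigma]_y=\sum_{b\in B_*}\sigma_{y-b}\in\mathbb F_2$. We call $y$ a \emph{defect} if $[\sigma]_y=1$. The formal Hamiltonian is $-\frac12\sum_y(-1)^{[\sigma]_y}$. At inverse temperature $\beta$ the Gibbs weight is therefore $\prod_yw([\sigma]_y)$, where
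\[
w(1)=q:=(1+e^\beta)^{-1},\qquad w(0)=1-q .
\]
We put $h=\hh(q)$, so that $h\sim\beta q$ as $\beta\to\infty$ and $-\log w(t)=h+\beta(t-q)$ for $t\in\{0,1\}$.

\subsubsection{Specific models}
On $\Z^2$ we consider the square plaquette model (SPM), $B_*=\{0,1\}^2$, and the triangular plaquette model (TPM), $B_*=\{0,e_1,e_2\}$. On $\Z^3$ we consider
\begin{align*}
&\text{the \emph{tetrahedral model}:} && B_*=\{0,e_1,e_2,e_3\}, && \tm(x)=x_1+x_2+x_3,\\
&\text{the \emph{square pyramid model}:} && B_*=\{0\}\cup(\{0,1\}^2\times\{1\}), && \tm(x)=x_3 .
\end{align*}
The first is the three dimensional TPM. The second is the model of \cite{TJG,JG} after a linear change of coordinates. In both cases $B_*\subset\{0,1\}^3$ contains a basis of $\Z^3$, and the \emph{time} $\tm$ equals $1$ on $B_*\setminus\{0\}$. Moreover, for every $b\in B_*\setminus\{0\}$ there is a linear form $\chi_b$ which vanishes at $b$ and is positive at the other nonzero points of $B_*$.

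Given the spins outside a finite set $V$, the values $([\sigma]_y)_{y\in V}$ are arbitrary and determine $\sigma_V$ by recursion in time. Hence $\prod_{y\in V}w([\sigma]_y)$ is a probability measure under which the defects are i.i.d. All four models have a unique Gibbs measure $\mu$, by \cite{CFMT} for $d=2$ and by Lemma \ref{lem:screen} for $d=3$. For $d=3$ it is the limit of the above measures as $V\uparrow\Z^3$.

\subsection{Random pinning}
Let $\tau\sim\mu$ be the \emph{reference configuration}. Let $P$ be an independent random set which contains each site independently with probability $c$. We write $\Pb$, $\E$ for their joint law, enlarged when necessary. For finite $A$ define the \emph{free} and the \emph{cavity} measure by
\[
\nu^0_A=\mu(\,\cdot\mid\sigma=\tau\text{ on }P\cap A),\qquad 
\nu^1_A=\mu(\,\cdot\mid\sigma=\tau\text{ on }P\cup A^c).
\]
By martingale convergence, as $A\uparrow\Z^d$ they converge a.s.\ to limits $\nu^0=\mu(\,\cdot\mid\sigma_P=\tau_P)$ and $\nu^1$. Both are Gibbs measures of the pinned system.

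For $a\in\{0,1\}$ and $x\in A$, let $M^a_{A,x}$ be the magnetisation at $x$ under $\nu^a_A$, computed with $P\setminus\{x\}$ in place of $P$. Put $Q^a_A(x)=\E[(M^a_{A,x})^2]$. This is the mean of $(-1)^{\sigma_x+\tau_x}$ for $\sigma\sim\nu^a_A$, given that $x$ is not pinned. More information increases this quantity. Hence $Q^a_A(x)$ is nondecreasing in $c$, $Q^0_A(x)$ is nondecreasing in $A$, and $Q^1_A(x)$ is nonincreasing in $A$. The \emph{overlap} and the \emph{cavity overlap} are
\[
Q(c)=\lim_{A\uparrow\Z^d}Q^0_A(0)\ \le\ \bar Q(c)=\lim_{A\uparrow\Z^d}Q^1_A(0).
\]

\section{Main results}

\subsection{The glass transition}

\begin{maintheorem}\label{thm:1}
Consider the tetrahedral or the square pyramid model. There is $\beta_0$ such that for every $\beta\ge\beta_0$ there exists $c_K=c_K(\beta)$, with $|c_K\log2-h|\le q\beta^{-14}$, for which the following holds.
\begin{enumerate}[(i)]
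\item $Q(c)\le\beta^{-11}$ for $c\le c_K$, and $Q(c)\ge1-\beta^{-11}$ for $c>c_K$.
\item At $c=c_K$ we have $\bar Q\ge1-\beta^{-11}$. Almost surely the decomposition of $\nu^0$ into extremal Gibbs measures of the pinned system has no atoms. In particular there are uncountably many such measures.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Since $\E[\nu^0(F)]=\mu(F)$ for every local $F$, the mean energy does not depend on $c$ and is analytic in $\beta$. The transition has no latent heat.
\end{remark}

\begin{remark}
Fix $0<c<c_K(\beta_0)$. For $\beta\ge\beta_0$ the overlap avoids the interval $(\beta^{-11},1-\beta^{-11})$, and $c_K(\beta)\to0$. Hence the overlap also jumps as a function of $\beta$. An arbitrarily small density of pins thus creates a Kauzmann transition at a positive temperature.
\end{remark}

\subsection{Point-to-set length and configurational entropy}
With $A_n=[-n,n]^d\cap\Z^d$, define
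\[
\lps(c)=\inf\{n:\ Q^1_{A_n}(0)\le1/2\},\qquad S(c)=\lim_{n\to\infty}|A_n|^{-1}H(\tau_{A_n}\mid P,\tau_{P\cap A_n}).
\]
The first is a cavity length for typical boundary conditions. The second is the entropy density of the pinned system.

\begin{maintheorem}\label{thm:2}
In the setting of Theorem \ref{thm:1}:
\begin{enumerate}[(i)]
\item $\lps(c)=\infty$ for $c\ge c_K$, and $\lps(c)\asymp(c_K-c)^{-1}$ as $c\uparrow c_K$, with constants depending on $\beta$.
\item $S$ is convex and $S(c_K)\le2\beta^{-14}q$. Its slope is at most $-(1-\beta^{-11})\log2$ to the left of $c_K$, and lies in $[-\beta^{-10},0]$ to the right of $c_K$.
\end{enumerate}
\end{maintheorem}

\subsection{Two dimensions}

\begin{maintheorem}\label{thm:3}
For the SPM and the TPM, and every $\beta>0$, we have $Q(c)=\bar Q(c)$ for all $c\in(0,1)$, and $Q$ is continuous on $(0,1)$.
\end{maintheorem}

\subsection{Summary}
In three dimensions the entropy $h$ of the liquid decreases at rate almost $\log2$ per pinned spin, and the transition occurs when it is almost exhausted. The exponent in Theorem \ref{thm:2} is that of a balance between a bulk term $(c_K-c)L^3$ and a surface term $L^2$. In two dimensions the disorder rounds the transition, as in \cite{IM,AW}. We make no attempt to optimise $\beta_0$ or the powers of $\beta$. We do not address the dynamics, or the end point of the transition line predicted in \cite{CB}.

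\section{Proof of Theorem \ref{thm:1}}

In this section $d=3$ and $\beta$ is large. We need several length scales. Let $r=2^k$ and $r_0$ be powers of two, and let $\ell$ be a multiple of $r_0$, such that
\[
\lambda:=q|B_*|^k\in[\beta^{1/10},5\beta^{1/10}],\qquad r/r_0\in[\beta^{70},2\beta^{70}],\qquad q\ell\in[\beta^5,2\beta^5].
\]
Put $J=\lfloor1/q\rfloor$, $\ell_0=\lceil\beta^2/q\rceil$ and $\delta=\beta^{-12}$. Since $|B_*|\in\{4,5\}$, we have $r\le q^{-0.51}$ and $r_0^3\ge q^{-1.28}$. We partition $\Z^3$ into \emph{cells} of side $r_0$, and into \emph{blocks} of side $\ell$ made of cells. Let $\L_L=[0,L\ell)^3\cap\Z^3$ and $\bar a=1-a$.

\subsection{Screening}
To \emph{erase} a plaquette means to replace its weight $w$ by the constant $1/2$. Erasing plaquettes has almost no effect at a distance.

\begin{lemma}\label{lem:screen}
Let $V$ be finite, fix the spins outside $V$, and let each $w_z$, $z\in V$, be $w$ or $1/2$. Suppose that the ball of radius $n$ around $y$ lies in $V$, and that $F\ge0$ does not depend on the spins in this ball. Then the values of $\sum_{\sigma}F(\sigma)\prod_{z\in V}w_z([\sigma]_z)$ for $w_y=w$ and for $w_y=1/2$ have a ratio within $2^{-\lfloor qn/6\rfloor}$ of $1$.
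\end{lemma}

\begin{proof}
The ratio is $1+(1-2q)\langle(-1)^{[\sigma]_y}\rangle$, where $\langle\cdot\rangle$ is the normalised measure with $w_y=1/2$. Write $w(t)=q+(1-2q)\1_{t=0}$ and use the Edwards--Sokal coupling. That is, given $\sigma$, let $E$ contain the erased sites, and each other $z\in V$ independently with probability $q/w([\sigma]_z)\ge q$. Given $E$, the law of $\sigma$ is proportional to $F$ on the configurations with no defect in $V\setminus E$.

Call $y$ \emph{free} if there is $s$, supported in the ball, with $[s]_y=1$ and $[s]=0$ off $E\cup\{y\}$. In that case $\sigma\mapsto\sigma+s$ preserves the conditional law and flips $[\sigma]_y$. So it suffices to bound the probability that $y$ is not free when $E$ is a Bernoulli$(q)$ set.

Let $\Delta$ be a cube of side $n$. The vectors $[s]$ with $s$ and $[s]$ supported in $\Delta$ form a subspace of $\mathbb F_2^\Delta$ of codimension at most $3n^2$. The unit vectors at the sites of $E\cap\Delta$ which are not free are linearly independent modulo this subspace. Hence, for a Bernoulli$(\rho)$ set and by translation invariance, $\rho n^3\,\Pb(y\text{ is not free})\le3n^2$. For $\rho=6/n$ this probability is at most $1/2$. A Bernoulli$(q)$ set dominates the union of $\lfloor qn/6\rfloor$ independent Bernoulli$(6/n)$ sets, and the claim follows.
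\end{proof}

Erasing all plaquettes which meet both a set and its complement makes the two sides independent. Applied to large cubes, this shows that $\mu$ is unique. For $n=\ell_0$ the error per erased plaquette is at most $q^{10}$.

\subsection{Free energies}
Put $\xi=[\tau]$ and $s=\sigma+\tau$. The \emph{disorder} $\omega_x=(\xi_x,\1_P(x))$ is i.i.d. Let
\[
\eta_x=\log w(\xi_x)+\1_P(x)\log2,\qquad\bar\eta=\E\eta_x=c\log2-h,\qquad\Theta_A(s)=\prod_{x\in P\cap A}2\cdot\1_{s_x=0},
\]
and $\eta(A)=\sum_{x\in A}\eta_x$. Let $\mu_V$ be the law of $s$ with $s=0$ off $V$ and weight $\prod_{y\in V}w(\xi_y+[s]_y)$. Its limit $\mu_\infty$ is the law of $\sigma+\tau$ for an independent $\sigma\sim\mu$. Define
\[
G^0(A)=\log\mu_\infty(\Theta_A),\qquad G^1(A)=\eta(A)-\log\nu^1_A(\sigma=\tau).
\]
For $V\supset A+B_*$ we have
\begin{equation}\label{eq:G1}
\mu_V\big(\Theta_V\1_{s=0\text{ off }A}\big)=\exp\big(G^1(A)+\eta(V\setminus A)\big).
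\end{equation}
Each $G^a(A)$ is a function of $\omega$ which changes by at most $C\beta$ when one bit of $\omega$ is changed. For $A\subset A'$,
\begin{equation}\label{eq:glue}
G^1(A)\le G^1(A')-\eta(A'\setminus A),\qquad \E\,e^{G^0(A)-G^0(A')}=1 .
\end{equation}
The identity holds because $e^{G^0(A')-G^0(A)}$ is the conditional likelihood of the pinned values in $A'\setminus A$ relative to the uniform law.

The means $g^a=\E G^a$ are $g^a(A)=\hat g^a(A)+a\bar\eta|A|$, where
\[
\hat g^0(A)=c|A|\log2-H(\tau_{P\cap A}\mid P),\qquad\hat g^1(A)=H(\tau_A\mid P,\tau_{P\cup A^c}).
\]
For $x\in A$ the increments $\hat g^a(A)-\hat g^a(A\setminus x)$ equal $c(\log2-H(\tau_x\mid P,\tau_{P\cap A\setminus x}))$ and $H(\tau_x\mid P,\tau_{P\cup A^c})$ respectively. They are nonnegative and increase with $A$. So $\hat g^a$ is nonnegative, increasing and supermodular. Since $(1-t^2)\log2\le\hh(\frac{1-t}2)\le\hh(\frac{1-t^2}2)$, we also have
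\begin{align}
\hat g^0(A)-\hat g^0(A\setminus x)&\le c\,Q^0_A(x), & 0\le\partial_c\hat g^0(A)&\le\log 2\sum_{x\in A}Q^0_A(x),\label{eq:inc0}\\
\hat g^1(A)-\hat g^1(A\setminus x)&\le\hh\Big(\tfrac{1-Q^1_A(x)}2\Big), & 0\le-\partial_c\hat g^1(A)&\le\sum_{x\in A}\hh\Big(\tfrac{1-Q^1_A(x)}2\Big).\label{eq:inc1}
\end{align}
Put $f^a_L=g^a(\L_L)/|\L_L|$. By the Markov property $g^1(\L_L)-g^0(\L_L)=O(|\partial\L_L|)$. By superadditivity, $f^0_L$ and $f^1_L$ therefore converge to a common limit $f$, and $a\bar\eta\le f^a_L\le f$.

We measure the failure of the two phases to be pure by
\[
\theta^a_L=\max_{x\in\L_L}|Q^a_{\L_L}(x)-a| .
\]
These quantities are nondecreasing in $L$, and continuous and monotone in $c$. Let $\cI_0=\{c:|\bar\eta|\le q\beta^{-14}\}$ and $\cI_L=\{c\in\cI_0:\theta^0_L,\theta^1_L\le40\delta\}$. These are nested closed intervals. Our goal is to show that none of them is empty.

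\begin{lemma}\label{lem:add}
Let $c\in\cI_L$, and let $A,A'$ be disjoint unions of blocks contained in a translate of $\L_L$. Then, for $a=0,1$,
\[
g^a(A\cup A')\le g^a(A)+g^a(A')+C\beta^{-9}|\partial A|,\qquad\big|g^a(A)-f^a_L|A|\big|\le C\beta^{-9}|\partial A| .
\]
\end{lemma}

\begin{proof}
For $a=1$ remove from $A$ the sites at distance $1$ from $A^c$. By \eqref{eq:inc1} this lowers $\hat g^1(A\cup A')$ by at most $C\hh(20\delta)|\partial A|$. On the two remaining sets $\hat g^1$ is additive. For $a=0$ remove the sites within distance $3\ell_0$ of $A^c$. By \eqref{eq:inc0} this costs at most $Cc\delta\ell_0|\partial A|\le C\beta^{-9}|\partial A|$. By Lemma \ref{lem:screen} the mutual information between the two remaining sets is at most $Cq^{10}|\partial A|$. This proves the first bound. The second follows from Lemma \ref{lem:linear}, applied on the lattice of blocks.
\end{proof}

\subsection{The two key estimates}
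The \emph{profile} of $s$ on a union of cells $V_1$ is the following function $m$. For $x\in V_1$, $m(x)$ is the positive part of the average of $(-1)^{s}$ over the cell of $x$. Elsewhere $m=0$. Let $\sD=\{m\ge1/2\}$. Given a finite set $V\supset V_1$, define
\begin{align*}
\cL(m)&=q^2\sum_{b\in B_*\setminus\{0\}}\sum_{j=1}^J\#\{x\in\sD:\ x-jb\notin\sD,\ x-b,\dots,x-jb\in V\},\\
\cC(m)&=h\sum_xm(x)(1-m(x))+\cL(m),\\
\cF(m)&=h\sum_x\log_2(1+m(x))+\cC(m)/\log^2\beta .
\end{align*}
The first term of $\cF$ is what the pins can pay for the profile $m$. The cost $\cC$ penalises intermediate values of $m$ and interfaces.

\begin{proposition}\label{prop:info}
Let $V$ be finite and let $V_1$ be a union of cells at distance more than $3r$ from $V^c$. Let $W$ be a random variable with finitely many values. Let $s$ be a random configuration such that $s_{V^c}$ and $(\xi_y+[s]_y)_{y\in V}$ are functions of $W$. Then the profile $m$ of $s$ on $V_1$ satisfies
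\[
I(\xi_V;W)\ge\E\,\cF(m)-\beta^{-15}q|V| .
\]
\end{proposition}

The proof is given in Section \ref{sec:info}. To use it we need to average over the pins. Let $V_2$ be a union of cells, let $m$ be the profile of a fixed $s$ on $V_2$, and let $n_i$ be the number of pins in the $i$-th cell. Given $n_i$, the pins in that cell avoid the support of $s$ with probability at most $(\frac{1+m}2)^{n_i}$. Hence
\begin{equation}\label{eq:pins}
\E\big[\Theta_{V_2}(s)\mid(n_i)_i\big]\le\exp\Big(h\sum_{x\in V_2}\log_2(1+m(x))+\bar\eta^+|V_2|+\cN\Big),
\end{equation}
where $\cN=\sum_i|n_i-cr_0^3|$. For $c\in\cI_0$ we have $\E\cN\le q^{1.1}|V_2|$.

\begin{corollary}\label{cor:Z}
Let $V,V_1$ be as in Proposition \ref{prop:info}, and let $\rho$ be a deterministic, finitely supported law for $s_{V^c}$. Then
\[
\cZ=\sum_s\rho(s_{V^c})\prod_{y\in V}w(\xi_y+[s]_y)\,e^{\cF(m)}\qquad\text{satisfies}\qquad\E\log\cZ\le\beta^{-15}q|V| .
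\]
Moreover $f\le\bar\eta^++2\beta^{-15}q$ for $c\in\cI_0$.
\end{corollary}

\begin{proof}
Given $\xi$, sample $s$ proportionally to the summand, and let $W=(s_{V^c},(\xi+[s])_V)$. Put $\mathbb R=\rho\otimes w^{\otimes V}$. Then $\E\log\cZ=\E\cF(m)-\E D(\mathrm{Law}(W|\xi)\,\|\,\mathbb R)$, and the last expectation is at least $I(\xi_V;W)$. For the second claim apply Jensen's inequality and \eqref{eq:pins} to \eqref{eq:G1} in a large cube, and use the first claim.
\end{proof}

We now define contours. Fix $a$ and a cube $\L$ made of blocks, and let $s=\sigma+\tau$ with $\sigma\sim\nu^a_\L$. Let $m$ be the profile of $s$ on $\L$, extended by $m=a$ outside $\L$. A block has \emph{type} $0$ if the average of $m$ over it is at most $\delta$, and type $1$ if this average is at least $1-\delta$. It is \emph{good} if it has a type and its $26$ neighbours have the same type. Otherwise it is \emph{bad}.

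Link two bad blocks if they are at distance at most $7$ on the lattice of blocks. The resulting components are the \emph{contours}. For a contour $\gamma$, let $\gamma^+$ be the union of the closed blocks within distance $3$ of $\gamma$. The sets $\gamma^+$ are connected and pairwise disjoint. The \emph{hull} of $\gamma$ is $\gamma^+$ together with the bounded components of its complement. A contour is \emph{external} if it is not in the hull of another one. The blocks outside all hulls form an infinite connected set of good blocks of type $a$.

\begin{proposition}\label{prop:contour}
Let $c\in\cI_L$ and $a\in\{0,1\}$. If $L\ge1$, assume that
\begin{equation}\label{eq:slack}
f^{\bar a}_L\le f^a_L+\beta^{-17/2}/(L\ell).
\end{equation}
Take $\L=\L_{L+2}$ and $n\ge1$. Then the probability, averaged over the disorder, that a given block lies in the hull of an external contour with at least $n$ blocks is at most $\exp(-(n/q)^{1/3})$. Moreover $\theta^a_{L+1}\le20\delta$.
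\end{proposition}

The proof is given in Section \ref{sec:contour}. We first conclude the proof of Theorem \ref{thm:1}.

\smallskip
\noindent$\bullet$ \emph{The critical point.} Proposition \ref{prop:contour} with $L=0$ gives $\cI_1=\cI_0$. Suppose that $\cI_L=[c_1,c_2]$ is not empty, where $L\ge1$. We claim that $f^1_L<f^0_L$ at $c_1$.

If $c_1$ is not the left end of $\cI_0$, then $\theta^1_L(c_1)=40\delta$. The inequality $f^1_L\ge f^0_L$ would give $\theta^1_L\le\theta^1_{L+1}\le20\delta$, a contradiction. If $c_1$ is the left end of $\cI_0$, use that $f^1_L\le2\beta^{-15}q$ at the point where $\bar\eta=0$ (Corollary \ref{cor:Z}). Integrating \eqref{eq:inc1} from that point to $c_1$ gives
\begin{equation}\label{eq:end}
f^1_L(c_1)\le\bar\eta+2\beta^{-15}q+C\hh(20\delta)|\bar\eta|\le-\tfrac12q\beta^{-14},\qquad\text{while } f^0_L(c_1)\ge0 .
\end{equation}
In the same way, using \eqref{eq:inc0}, we get $f^1_L>f^0_L$ at $c_2$. By continuity $f^0_L=f^1_L$ at some $c\in\cI_L$. At this $c$ Proposition \ref{prop:contour} applies to both values of $a$, so $c\in\cI_{L+1}$.

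Hence there is $c_K\in\bigcap_L\cI_L$. It satisfies $Q(c_K)\le40\delta$ and $\bar Q(c_K)\ge1-40\delta$. Applying Lemma \ref{lem:add} to $\L_L\subset\L_{L'}$ and letting $L'\to\infty$, we also obtain
\begin{equation}\label{eq:fL}
|f^a_L-f|\le C\beta^{-9}/(L\ell)\qquad\text{at }c=c_K .
\end{equation}

\noindent$\bullet$ \emph{The jump.} We use the area identity of coding theory \cite{MMU}, which holds in any dimension. The derivative in $c$ of $H(\tau_A\mid P,\tau_{P\cap A})$ is $-\sum_{x\in A}H(\tau_x\mid P,\tau_{P\cap A\setminus x})$. The same holds with an additional conditioning on $\tau_{A^c}$. Subtracting, integrating and using Pinsker's inequality,
\begin{equation}\label{eq:area}
\int_0^1\sum_{x\in A}\E\big[(M^1_{A,x}-M^0_{A,x})^2\big]\,dc\le2I(\tau_A;\tau_{A^c})\le C|\partial A| .
\end{equation}
The summand equals $Q^1_A(x)-Q^0_A(x)$. Taking $A=A_n$ and using monotonicity in the volume, we get
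\begin{equation}\label{eq:area2}
\int_0^1\big(Q^1_{A_{2n}}(0)-Q\big)\,dc\le C/n .
\end{equation}
So $Q=\bar Q$ for almost every $c$. Both functions are nondecreasing, hence $Q(c)\ge\bar Q(c_K)$ for $c>c_K$. This proves (i).

\smallskip
\noindent$\bullet$ \emph{Pure states.} Let $c=c_K$. By \eqref{eq:fL}, Proposition \ref{prop:contour} applies for all $L$ and both $a$. We pass to the infinite volume limit. For $\sigma\sim\nu^0$, a cluster of type $1$ blocks of diameter $R$ through a given block has probability at most $\exp(-\kappa R^{1/3})$. So a.s.\ all such clusters are finite. For $\sigma\sim\nu^1$, an infinite cluster of type $1$ blocks comes within distance $R$ of the origin with probability at least $1-\exp(-\kappa R^{1/3})$. So a.s.\ there is one. Thus $\nu^1$ and $\nu^0$ are a.s.\ mutually singular.

Given the pinned values, $\tau$ has law $\nu^0$. By \cite[Theorem 7.26]{Ge}, $\nu^1$ is then a.s.\ extremal, and its law is the extremal decomposition of $\nu^0$. An atom of this decomposition would be absolutely continuous with respect to $\nu^0$. This proves (ii).\qed

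\subsection{Proof of Proposition \ref{prop:contour}}\label{sec:contour}
Let $\gamma$ be an external contour with $n$ blocks and put $\varepsilon_n=\beta^{-9}\ell^2n$. We call a random variable $X$ \emph{small} if $\E e^{tX}\le e^{Ct\varepsilon_n}$ for $t=\beta^{-11}/\ell$. Conditional expectations of small variables are small, and
\begin{equation}\label{eq:small}
\Pb(X>(C+1)\varepsilon_n)\le\exp(-\beta^{-20}\ell n).
\end{equation}
A variable with $\E e^X\le1$ is small. So is a function of $Cn\ell^3$ bits of $\omega$ with mean at most $C\varepsilon_n$ and differences bounded by $C\beta$. Below, ``small'' stands for a sum of boundedly many such terms.

\smallskip
\noindent\emph{Step 1: choice of the cut.} Shift the grid of blocks by $z\in[0,\ell)^3$, and let $\Gamma$ be the union of the shifted blocks which intersect $\gamma^+$. As a subset of $\mathbb R^3$ the set $\Gamma$ is connected, so each component of its complement has a connected boundary. This boundary runs through good blocks, which therefore have a common type. Let $U^0$ and $U^1$ be the unions of the components of type $0$ and $1$. The unbounded component has type $a$. The sets $U^0$ and $U^1$ are at distance more than $2\ell$, and $U^{\bar a}$ is at distance at least $\ell$ from $\L^c$.

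Let $\sZ$ be the set of sites within $10\ell_0$ of the boundary of $\Gamma$. Let $\sK$ be the set of sites within distance $1$ of both $U^1$ and $\Gamma$. Averaging over $z$ shows that $z$ can be chosen so that
\begin{equation}\label{eq:cut}
\sum_{x\in\sZ}|m(x)-\mathrm{type}(x)|\le C\delta\ell_0\ell^2n,\qquad\#\{x\in\sK:s_x=1\}\le C\delta\ell^2n,
\end{equation}
where $\mathrm{type}(x)$ is the type of the block containing $x$.

Let $U^+$ be the $2\ell_0$-neighbourhood of $U^0$, and let $\Sigma$ be the set of sites whose plaquette meets both $U^+$ and its complement. Put $V=\Gamma\setminus(U^+\cup\Sigma)$. Let $V_2$ be the union of the cells contained in $\Gamma\setminus\sK$, and also in $\L$ if $a=0$. Let $V_1$ be the union of those cells of $V_2$ which are at distance more than $4\ell_0$ from $U^0$ and more than $4r$ from $U^1$. Put $m_1=m\1_{V_1}$.

\smallskip
\noindent\emph{Step 2: the cost.} We claim that
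\begin{equation}\label{eq:cost}
\cC(m_1)\ge\kappa\,\delta^{2/3}\ell^2n=\kappa\beta\varepsilon_n .
\end{equation}
Let $u=\1_{m\ge1/2}$ on $\Gamma$, and $u=i$ on $U^i$. Put
\[
\cP=q^2\sum_{b\in B_*\setminus\{0\}}\sum_{j=1}^J\|u-u(\cdot-jb)\|_1 .
\]
Since $u-a$ has finite support, exactly half of the pairs counted in $\cP$ have $u(x)=1$ and $u(x-jb)=0$. Each such pair either is counted in $\cL(m_1)$, or contains a site of $\sZ$ at which $|m-\mathrm{type}|\ge1/2$. By \eqref{eq:cut}, $\cL(m_1)\ge\frac12\cP-C\varepsilon_n$.

Let $b_1,b_2,b_3\in B_*$ be a basis of $\Z^3$. Let $\bar u$ be the average of $u$ over the shifts by $\sum_ij_ib_i$, with $0\le j_i<J$. By the triangle inequality,
\[
\|u-\bar u\|_1\le C\cP/q,\qquad\|\nabla\bar u\|_1\le C\cP .
\]
For each block of $\gamma$, consider the cube $\Delta$ formed by it and its neighbours. On $\Delta$ we have $m_1=m$, and the average of $m$ lies in $[\delta/27,1-\delta/27]$. Since $|m-u|\le2m(1-m)$, one of the following holds:
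\begin{itemize}
\item $\sum_\Delta m(1-m)\ge\kappa\delta\ell^3$;
\item $\sum_\Delta|u-\bar u|\ge\kappa\delta\ell^3$;
\item every level set $\{\bar u>t\}$ with $t\in[\frac13,\frac23]$ has density in $[\kappa\delta,1-\kappa\delta]$ in $\Delta$.
\end{itemize}
In the last case the isoperimetric inequality in $\Delta$ gives $\sum_\Delta|\nabla\bar u|\ge\kappa\delta^{2/3}\ell^2$. As $q\delta\ell\ge\delta^{2/3}$, summing over $\gamma$ yields $h\sum m_1(1-m_1)+\cP\ge\kappa\delta^{2/3}\ell^2n$. This proves \eqref{eq:cost}.

\smallskip
\noindent\emph{Step 3: factorisation.} Fix the \emph{data} consisting of $\gamma$, $z$ and the types of the components. Let $\cE$ be the event that $s$ produces these data and satisfies \eqref{eq:cut}. Setting $s=0$ on $\sK$ changes the weight of a configuration in $\cE$ by a factor at most $e^{C\beta\delta\ell^2n}$. This map is at most $e^{C\delta\log(1/\delta)\ell^2n}$-to-one. Hence $\nu^a_\L(\cE)\le e^{C\varepsilon_n}\nu^a_\L(\cE')$, where $\cE'$ is the event that
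\[
s=0\text{ on }\sK\ (\text{and off }\L\text{ if }a=1),\qquad\cC(m_1)\ge\kappa\beta\varepsilon_n,\qquad\sum_{V_2\setminus V_1}m\le C\delta\ell_0\ell^2n .
\]
For a large cube $\Delta$ we have
\[
\nu^0_\L(\cE')=e^{-G^0(\L)}\mu_\infty(\1_{\cE'}\Theta_\L),\qquad\nu^1_\L(\cE')=e^{-G^1(\L)-\eta(\Delta\setminus\L)}\mu_\Delta(\1_{\cE'}\Theta_\Delta).
\]
We replace the last factor by its conditional expectation given $\xi$, the pins outside $V_2$, and the number of pins in each cell of $V_2$. The logarithm of the ratio is small. By \eqref{eq:pins}, on $\cE'$ the effect is to replace $\Theta_{V_2}$ by at most
\[
\exp\big(\cF(m_1)-\kappa\beta\varepsilon_n/\log^2\beta+C\varepsilon_n+\cN\big).
\]
Each remaining pin in $\Gamma$ contributes at most a factor $2$. The number of these pins is small, and so is $\cN$.

We now drop all constraints on $s$ in $\Gamma\setminus\sK$. The integrand then no longer depends on the spins within $\ell_0$ of $\Sigma$. By Lemma \ref{lem:screen} we may erase the plaquettes of $\Sigma$ at the cost of a factor $e^{C\varepsilon_n}$. Because $s=0$ on $\sK$, the sum is now bounded by a product of three factors.
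\begin{itemize}
\item The sum over $U^+$ is at most $e^{G^0(U^0\cap\L)+C\varepsilon_n}$, by Lemma \ref{lem:screen} again and letting $\Delta\uparrow\Z^3$.
\item The sum over $U^1$ is at most $e^{G^1(U^1\cap\L)+\eta(U^1\cap\Delta\setminus\L)}$, by \eqref{eq:G1}.
\item The remaining sum is at most the quantity $\cZ$ of Corollary \ref{cor:Z}, with $\rho$ uniform on $\Sigma\setminus U^+$ and zero elsewhere.
\end{itemize}
By Corollary \ref{cor:Z} and bounded differences, $\log\cZ$ is small. So is $-\eta(\Gamma\setminus\L)$. With $A=U^{\bar a}$ and $O=U^a\cap\L$ we conclude that
\begin{equation}\label{eq:peierls}
\log\nu^a_\L(\cE)\le-\frac{\kappa\beta\varepsilon_n}{\log^2\beta}+G^{\bar a}(A)+G^a(O)-G^a(\L)+\text{small}.
\end{equation}

\noindent\emph{Step 4: resampling the disorder.} Let $A'$ and $A''$ be obtained by adding to $A$ one and two layers of shifted blocks. Let $\L'\supset A$ be a cube of $L^3$ shifted blocks which depends only on $z$, and put $O'=\L'\setminus A''$. (If $L=0$ then $A$ is empty.)

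For both indices $i$, up to deterministic errors at most $\varepsilon_n$, the following hold: $G^i(A)$ is a function of $\omega_{A'}$; $G^i(O)$ and $G^i(O')$ are functions of $\omega_{(A')^c}$; and $G^i$ is additive on the pairs $(A,O)$ and $(A,O')$. For $i=1$ this is exact. For $i=0$ it follows by erasing the plaquettes on the boundary of $A'$. Hence by \eqref{eq:glue}
\[
G^a(A)+G^a(O)\le G^a(\L)+\text{small},\qquad G^{\bar a}(A)+G^{\bar a}(O')\le G^{\bar a}(\L')+\text{small}.
\]
Take the conditional expectation of the first inequality given $\omega_{(A')^c}$, and of the second given $\omega_{A'}$. Adding the results,
\begin{equation}\label{eq:swap}
G^{\bar a}(A)+G^a(O)-G^a(\L)\le X+X'+\big[g^{\bar a}(\L')-g^{\bar a}(O')-g^a(A)\big]+\text{small},
\end{equation}
where
\[
X=\E[G^a(\L)\mid\omega_{(A')^c}]-G^a(\L),\qquad X'=\E[G^{\bar a}(\L')\mid\omega_{A'}]-g^{\bar a}(\L').
\]
The set $A''\setminus A$ has at most $Cn$ blocks, and $|f^i_L|\le Cq\beta^{-14}$ by Corollary \ref{cor:Z}. So by Lemma \ref{lem:add} the bracket in \eqref{eq:swap} is at most $(f^{\bar a}_L-f^a_L)|A|+C\varepsilon_n$. Since $|A|\le L\ell|\partial A|\le CL\ell^3n$, assumption \eqref{eq:slack} bounds it by $C\beta^{1/2}\varepsilon_n$.

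\smallskip
\noindent\emph{Step 5: conclusion.} There are at most $C^n\ell^3$ data with $n$ blocks whose hull contains a given block. By \eqref{eq:small} and a union bound, all the small terms are at most $C\varepsilon_n$ for all these data, except with probability $e^{-n/\sqrt q}$. By Lemma \ref{lem:chain}, $|X|,|X'|\le\varepsilon_n$ for all these data, except with probability $C\ell^3\exp(-\kappa q^{-1/2}n^{1/3})$. Otherwise \eqref{eq:peierls} and \eqref{eq:swap} give $\nu^a_\L(\cE)\le e^{-\varepsilon_n}$. Summing over the data and over the sizes proves the first assertion.

In particular each block has type $a$, except with probability $\exp(-q^{-1/3})$. For $x\in\L$ the mean of $(-1)^{s_x}$ is $c+(1-c)Q^a_\L(x)$. Hence the average of $|Q^a_\L-a|$ over any block of $\L$ is at most $\frac52\delta$. For $x\in\L_{L+1}$ and $z\in[0,\ell)^3$, monotonicity in the volume gives $|Q^a_{\L_{L+1}}(x)-a|\le|Q^a_\L(x+z)-a|$. The points $x+z$ lie in at most $8$ blocks, so averaging over $z$ gives $\theta^a_{L+1}\le20\delta$.\qed

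\subsection{Proof of Proposition \ref{prop:info}}\label{sec:info}
We write $\ngl$ for a quantity of size $O(\beta^{-18}q|V|)$. Since $H(m)\le q^{1.27}|V|$, we may add $m$ to $W$ and assume that $m$ is a function of $W$. Put
\[
\cJ=\max_{|v|\le2r}\sum_xm(x)\big(1-m(x+v)\big).
\]
Then $\sum m(1-m)\le\cJ$, and $\#\{x\in\sD:x+v\notin\sD\}\le4\cJ$ for $|v|\le2r$. We will prove the two bounds
\begin{align}
I(\xi_V;W)&\ge\E\Big[h\sum\log_2(1+m)+\kappa h\cJ\Big]-\ngl,\label{eq:first}\\
I(\xi_V;W)&\ge\E\Big[h\sum\log_2(1+m)-C(\log\beta)h\cJ+\kappa\cL(m)\Big]-\ngl.\label{eq:second}
\end{align}
Their convex combination with weight $(\log\beta)^{-3/2}$ on \eqref{eq:second} gives the proposition.

\subsubsection{Gaskets}
The \emph{gasket} of size $r=2^k$ is $S_r=\{\sum_{j<k}2^jb_j:b_j\in B_*\}$. It has $|B_*|^k$ points, because $B_*\subset\{0,1\}^3$. Squaring is additive for polynomials over $\mathbb F_2$, and therefore
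\begin{equation}\label{eq:frob}
\sum_{b\in B_*}s_{x-rb}=\sum_{y\in x-S_r}[s]_y .
\end{equation}
We write $S=S_r$ and $N_x=\sum_{y\in x-S}\xi_y$. The variable $N_x$ is binomial with mean $\lambda$. Define
\[
Tu(y)=\frac1{|S|}\sum_{v\in S}u(y+v),\qquad K_r(v)=\frac{|S_r\cap(S_r+v)|}{|S_r|}.
\]
The next lemma is proved in the appendix.

\begin{lemma}\label{lem:gasket}
\begin{enumerate}[(a)]
\item Let $r'\le r$ be a power of two. Then $K_{r'}(v)\le4/5$ for $v\ne0$, and $\#\{v:K_{r'}(v)\ge e^{-t}\}\le\beta^{Ct}$ for $t\ge1$.
\item Let $u:\Z^3\to[0,1]$ have cell averages $m$. Then
\[
\sum Tu\,(1-Tu)\ge0.45\sum m(1-m)+\kappa\cJ-C(r_0/r)|V| .
\]
\end{enumerate}
\end{lemma}

\subsubsection{The defects are equidistributed}
Suppose that $(F_y)_{y\in V}$ are functions of a random variable $Y$, and that $t|F_y|\le1$. The entropy inequality gives
\begin{equation}\label{eq:DV}
\Big|\E\sum_y(\xi_y-q)F_y\Big|\le t^{-1}I(\xi_V;Y)+tq\,\E\sum_yF_y^2 .
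\end{equation}
In particular, taking $t=q^{0.13}$,
\begin{equation}\label{eq:T1}
\Big|\E\sum_y(\xi_y-q)F_y\Big|\le q^{1.1}|V|\qquad\text{if the }F_y\in[-1,1]\text{ are functions of }m .
\end{equation}
Put $\psi(t)=2t-t^2$.

\begin{lemma}\label{lem:equi}
Let $u:\Z^3\to[0,1]$ be any random function with cell averages $m$. Then
\[
\beta\,\E\sum_y(\xi_y-q)\,\psi(Tu(y))\ge-\beta^{-1/50}h\,\E\cJ-\ngl .
\]
\end{lemma}

\begin{proof}
Let $v=u-m$, so that $\|v\|_1\le2\sum m(1-m)\le2\cJ$. We have $\psi(Tu)=\psi(Tm)-F(Tv)$, where $F_y(t)=t^2-2(1-Tm(y))t$. The term $\psi(Tm)$ is covered by \eqref{eq:T1}.

Let $\rho=\lambda^{-1/2}$ and let $Z$ be an independent Bernoulli$(\rho q)$ set. Conditionally independently, let $\hat v_x=\mathrm{sign}(v_x)$ with probability $|v_x|$, and $\hat v_x=0$ otherwise. The estimator
\[
\hat t_y=(\rho\lambda)^{-1}\sum_{x\in Z\cap(y+S)}\hat v_x
\]
has conditional mean $Tv(y)$ and conditional variance at most $T|v|(y)/(\rho\lambda)$. Since $F_y$ is a monic quadratic,
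\[
\E\sum_y(\xi_y-q)F_y(Tv(y))\le\E\sum_y(\xi_y-q)F_y(\hat t_y)+\frac q{\rho\lambda}\E\|v\|_1 .
\]
The sites with $|Z\cap(y+S)|>2\rho\lambda$ contribute at most $Cqe^{-\kappa\rho\lambda}|V|$, because $Z$ is independent of $\xi$. At the other sites $|F_y(\hat t_y)|\le4|\hat t_y|\le8$. Moreover $\E\sum\hat t_y^{\,2}\le2\E\|v\|_1$. The variable $Y=(m,Z,\hat v_Z)$ satisfies
\[
I(\xi_V;Y)\le H(m)+\rho q\sum_xH(\hat v_x)\le C\rho q\log\beta\ \E\|v\|_1+\beta^{-50}q|V| .
\]
Now \eqref{eq:DV} with $t=\sqrt\rho$ gives the claim, as $\sqrt\rho\le\beta^{-1/40}$.
\end{proof}

\subsubsection{Defects are determined where the overlap is large}

\begin{lemma}\label{lem:clean}
Let $\pi_y=\E[\xi_y|W]$. Then $\E\sum_{y\in\sD}\pi_y(1-\pi_y)\le Cq\log\beta\ \E\cJ+\beta^{-50}q|V|$.
\end{lemma}

\begin{proof}
Let $(\xi',s')$ be a conditionally independent copy of $(\xi_V,s)$ given $W$. The left side is the expected number of $y\in\sD$ with $\xi_y=1$ and $\xi'_y=0$. Choose a power of two $r'$ with $10^{-3}\le q|S_{r'}|\le10^{-2}$, and write $S'=S_{r'}$, $K'=K_{r'}$.

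Call $z\ne y$ \emph{near} $y$ if $K'(y-z)\ge\beta^{-2}$. By Lemma \ref{lem:gasket}(a) there are at most $q^{-1/10}$ such sites. The sum of $\xi_zK'(y-z)$ over the other $z\neq y$ has mean at most $10^{-2}$ and terms at most $\beta^{-2}$. By Chernoff's bound it exceeds $1/20$ with probability at most $q^2$. The same holds for $\xi'$. So, except for a set of sites $y$ of expected size $Cq^{1.8}|V|$, a defect $y$ of $\xi$ has no near defect in $\xi$ and at most one in $\xi'$, and
\[
\sum_{z\ne y}(\xi_z+\xi'_z)K'(y-z)\le\tfrac1{20}+\tfrac1{20}+\tfrac45=\tfrac9{10}.
\]
Consider such a $y$ with $\xi'_y=0$. For at least a tenth of the points $x\in y+S'$, the site $y$ is the only defect of $\xi$ or $\xi'$ in $x-S'$. On $V$ we have $[s+s']=\xi+\xi'$ modulo $2$. So by \eqref{eq:frob}, for each such $x$ one of the sites $x-r'b$ has $s=1$ or $s'=1$.

Let $d_z=\1_\sD(z)(\1_{s_z=1}+\1_{s'_z=1})$. Then $\sum_zd_z=\sum_\sD(1-m)\le2\cJ$. The number of the sites $y\in\sD$ under consideration is at most
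\[
\frac{10}{|S'|}\sum_{y\in\sD}\xi_y\sum_{x\in y+S'}\sum_{b\in B_*}\big(d_{x-r'b}+\1_{x-r'b\notin\sD}\big).
\]
By \eqref{eq:T1} the indicators contribute at most $Cq\,\E\cJ+Cq^{1.1}|V|$ in expectation. For the terms with $d$ we sum over $y$ first. The number of defects of $\xi$ in $x-S'$ is at most $C\log\beta$, up to an excess of mean $\beta^{-60}$. This gives the claim.
\end{proof}

\subsubsection{Unpredictable defects destroy the overlap}
This is the main step. Put $i_0=\lceil\beta^{250}\rceil$ and $\alpha=\beta^{-270}$. Let $R_1,R_2,\dots$ be independent Bernoulli$(\alpha)$ subsets of $V$, independent of everything else. For $i<i_0$ let $\cH^i_n$ be generated by $W$, by $R_1,\dots,R_i$ and the values of $\xi$ on these sets, and by the $\xi_y$ with $y\in V$ and $\tm(y)\le n$.

For $x\in V_1$ let $n(x)+r$ be the largest time in the cell of $x$. With $\pi_0=\exp(-\beta^{1/2})$ define
\[
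\pi_{y,n}=\E[\xi_y\mid\cH^i_n],\quad 
\mathsf a_x=\sum_{y\in x-S}\pi_{y,n(x)}\1_{\pi_{y,n(x)}\le\pi_0},\quad 
\mathsf b_x=\big|\E[(-1)^{s_x}\mid\cH^i_{n(x)}]\big| .
\]
Thus $\mathsf a_x$ is the expected number of defects in $x-S$ whose position cannot be guessed, and $\mathsf b_x$ is the bias at $x$. The lemma says that these defects reduce the bias as if they were independent.

\begin{lemma}\label{lem:damp}
For some $i<i_0$ we have $\E\sum_{x\in V_1}(\mathsf b_x-e^{-2\mathsf a_x})^+\le\beta^{-50}|V|$.
\end{lemma}

\begin{proof}
Fix $i$ and $n$. Write $\cH=\cH^i_n$, $\pi_y=\pi_{y,n}$, $\sE=\{y:\pi_y\le\pi_0\}$ and $X=\{x\in V_1:n(x)=n\}$. For $x\in X$ and $b\ne0$ the variable $s_{x-rb}$ is $\cH$-measurable. By \eqref{eq:frob}, $\mathsf b_x=|F_x(1)|$, where
\[
F_x(t)=\E\Big[\prod_{y\in x-S}(1-2t_y\xi_y)\ \Big|\ \cH\Big],\qquad t_y=t\text{ on }\sE,\quad t_y=1\text{ off }\sE .
\]
Let $\Phi_{x,y}$ be the same product with the factor $y$ omitted. Differentiating in $t\in[0,1]$,
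\[
F_x'+2\mathsf a_xF_x=-2\sum_{y\in(x-S)\cap\sE}\Cov(\xi_y,\Phi_{x,y}\mid\cH)+O(\pi_0\mathsf a_x).
\]
Also $|F_x(1)|\le e^{-2\mathsf a_x}+\int_0^1|F_x'+2\mathsf a_xF_x|\,dt$. Fix $t$ and let $\zeta_x$ be the sign of the above sum of covariances. It is $\cH$-measurable. Summing over $x\in X$, we have to bound
\begin{equation}\label{eq:cov}
|S|\ \E\sum_{y\in\sE}\Cov(\xi_y,\Psi_y\mid\cH),\qquad\Psi_y=\frac1{|S|}\sum_{x\in X\cap(y+S)}\zeta_x\Phi_{x,y}\in[-1,1].
\end{equation}

The point is that $\Psi_y$ can be estimated from the sparse sample $R_{i+1}$. Let
\[
\hat\Phi_{x,y}=\prod_{z\in(x-S)\setminus\{y\}}\big(1-2t_z\xi_z\1_{z\in R_{i+1}}/\alpha\big).
\]
Given $\xi$ and $\cH$, this variable has mean $\Phi_{x,y}$ and absolute mean at most $3^{N_x}$. It is bounded by $(2/\alpha)^{N_x}$. Define $\hat\Psi_y$ like $\Psi_y$, with $\hat\Phi$ in place of $\Phi$, and then truncate it to $[-1,1]$. The error made by replacing $\Psi_y$ with $\hat\Psi_y$ in \eqref{eq:cov} is at most
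\[
|S|\ \E\sum_{y\in\sE}(\xi_y+\pi_y)\,|\Psi_y-\hat\Psi_y| .
\]
We split it into three contributions. Put $K_0=\exp(-\beta^{1/4})$.
\begin{itemize}
\item \emph{There is a defect $z\ne y$ with $K_r(y-z)\ge K_0$.} By Lemma \ref{lem:gasket}(a) this event contributes at most $2|S|(q+\pi_0)q\beta^{C\beta^{1/4}}\le\exp(-\beta^{1/4})$ for each $y$.
\item \emph{The terms with $N_x>30\lambda$.} Summed over $y$, each $x$ contributes at most
\[
2\,\E\big[(N_x+\mathsf a_x)3^{N_x}\1_{N_x>30\lambda}\big]\le e^{-\lambda}.
\]
Here we used $\mathsf a_x\le\E[N_x|\cH]$, the Cauchy--Schwarz inequality and $\E[9^{N_x}\1_{N_x>30\lambda}]\le e^{(9e-31)\lambda}$.
\item \emph{The other terms, when there is no such defect $z$.} Given $\xi$ and $\cH$, the variables $\hat\Phi_{x,y}$ and $\hat\Phi_{x',y}$ are independent unless $x-S$ and $x'-S$ share a defect other than $y$. For a given $x$ this happens for at most $30\lambda K_0|S|$ points $x'\in y+S$. So the normalised sum has conditional variance at most $30\lambda K_0(2/\alpha)^{60\lambda}\le K_0^{1/2}$. The contribution is at most $2\lambda K_0^{1/4}$ for each $y$.
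\end{itemize}

It remains to bound the covariance with $\hat\Psi_y$. This variable is a function of $\cH$ and $Y=(R_{i+1},\xi_{R_{i+1}\setminus y})$. Let $\pi'_y=\E[\xi_y\mid\cH,Y]$ and $I^i_{y,n}=I(\xi_y;Y\mid\cH)$. The relative entropy of two Bernoulli laws with parameters $\pi',\pi$ is at least $(\pi'-\pi)^2/(2\pi+2\pi')$. Hence, by Cauchy--Schwarz,
\[
\E\,|\Cov(\xi_y,\hat\Psi_y\mid\cH)|\le\E|\pi'_y-\pi_y|\le2(qI^i_{y,n})^{1/2}.
\]
As $Y$ is $\cH^{i+1}_n$-measurable, $\sum_{i<i_0}I^i_{y,n}\le H(\xi_y)=h$. Each $y$ occurs for at most $2r/r_0$ values of $n$. So for some $i$ the total over $y$ and $n$ is at most
\[
C|S|\,\frac r{r_0}\Big(\frac{qh}{i_0}\Big)^{1/2}|V|\le C\beta^{-54}|V| .
\]
All other errors are smaller than any power of $\beta^{-1}$ times $|V|$.
\end{proof}

\subsubsection{Proof of \eqref{eq:first}}
Fix $i$ as in Lemma \ref{lem:damp}. The $\sigma$-field $\cH^i_{n(x)}$ is the same for all $x$ in a cell, and $m$ is a function of $W$. So the average of $\mathsf b$ over each cell of $V_1$ is at least $m$. Multiplying $\mathsf b$ by a suitable factor in each cell, we obtain a function $0\le u\le\mathsf b$ with cell averages $m$, such that $u(x)$ is $\cH^i_{n(x)}$-measurable. We put $u=0$ off $V_1$.

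Let $\phi_y$ be obtained from $Tu(y)$ by omitting the terms $u(x)$ with $n(x)\ge\tm(y)$. Then $\phi_y$ is $\cH^i_{\tm(y)-1}$-measurable. The omitted points $x=y+v$ have $\tm(v)\ge r-3r_0$. This forces the top $\log_2(r/r_0)-2$ digits $b_j$ of $v$ to be nonzero. Hence
\[
0\le Tu(y)-\phi_y\le(4/5)^{\log_2(r/r_0)-2}\le\beta^{-20}.
\]

Put $\pi^*_y=\pi_{y,\tm(y)-1}$. We reveal $\xi$ first on $R_1\cup\dots\cup R_i$, and then in the order of time. This gives $H(\xi_V|W)\le i_0\alpha h|V|+\E\sum_y\hh(\pi^*_y)$. By concavity $\hh(\pi)\le h+\beta(\pi-q)$, so
\[
\hh(\pi^*_y)\le2\phi_y\hh(\pi^*_y)+(1-\psi(\phi_y))\big(h+\beta(\pi^*_y-q)\big).
\]
In expectation we may replace the last $\pi^*_y$ by $\xi_y$. We find
\begin{equation}\label{eq:chain}
I(\xi_V;W)\ge h\,\E\sum\psi(Tu)+\beta\,\E\sum(\xi-q)\psi(Tu)-2\,\E\sum_y\phi_y\hh(\pi^*_y)-\ngl .
\end{equation}
Now $\sum\psi(Tu)=\sum m+\sum Tu(1-Tu)$. Since $(t-\log(1+t))/t^2$ is decreasing, $\log_2(1+t)\le t+0.45\,t(1-t)$ on $[0,1]$. By Lemmas \ref{lem:gasket}(b) and \ref{lem:equi}, the first two terms of \eqref{eq:chain} are therefore at least $\E[h\sum\log_2(1+m)+\kappa h\cJ]-\ngl$.

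It remains to show that the third term is $o(h)\,\E\cJ+\ngl$ as $\beta\to\infty$. By Jensen's inequality,
\[
\E\sum_y\phi_y\hh(\pi^*_y)\le\frac1{|S|}\,\E\sum_{x\in V_1}u(x)\sum_{y\in x-S}\hh(\pi_{y,n(x)}).
\]

\noindent$\bullet$ \emph{The terms with $\pi_{y,n(x)}\le\pi_0$.} Here we use $\hh(\pi)\le C\beta\pi+\hh(q^3)$. The contribution is at most $C\beta|S|^{-1}\E\sum_xu(x)\mathsf a_x+\ngl$. Let $e_x=(\mathsf b_x-e^{-2\mathsf a_x})^+$, so that $u(x)\le e^{-2\mathsf a_x}+e_x$. Using $t\log(1/t)\le C(\log\beta)\,t(1-t)+\beta^{-50}$ we get
\[
u(x)\mathsf a_x\le C\log\beta\,\big(u(x)(1-u(x))+e_x\big)+e_x\mathsf a_x+\beta^{-50}.
\]
We have $\sum u(1-u)\le\sum m(1-m)\le\cJ$. By Lemma \ref{lem:damp} and Cauchy--Schwarz, $\E\sum e_x\mathsf a_x\le C\lambda\beta^{-25}|V|$. The contribution is thus at most $C\lambda^{-1}(\log\beta)\,h\,\E\cJ+\ngl$.

\smallskip
\noindent$\bullet$ \emph{The terms with $\pi_{y,n(x)}>\pi_0$.} Here we use $\hh(\pi)\le C\beta^{1/2}\pi(1-\pi)+2\pi\hh(\pi_0)$. The second summand contributes $\ngl$. It then suffices to show that
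\[
\frac1{|S|}\,\E\sum_{x}\sum_{y\in x-S}u(x)\,\pi_{y,n(x)}(1-\pi_{y,n(x)})\le Cq\log\beta\ \E\cJ+C\beta^{-50}q|V| .
\]
For the pairs with $y\in\sD$, bound $u$ by $1$ and use Jensen's inequality and Lemma \ref{lem:clean}. For the other pairs the expectation of the summand is at most that of $u(x)\xi_y$. Those with $x\in\sD$ and $y\notin\sD$ contribute at most $4q\,\E\cJ+q^{1.1}|V|$, by \eqref{eq:T1}. Those with $x\notin\sD$ contribute at most
\[
\frac1{|S|}\,\E\sum_{x\notin\sD}u(x)N_x\le2q\,\E\sum_{x\notin\sD}m(x)+qe^{-\kappa\lambda}|V|\le4q\,\E\cJ+qe^{-\kappa\lambda}|V| .
\]
This completes the proof of \eqref{eq:first}.

\subsubsection{Proof of \eqref{eq:second}}
We write $I(\xi_V;W)=\E D(\mathrm{Law}(\xi_V|W)\,\|\,w^{\otimes V})$ and use the chain rule for relative entropy given $W$. We first reveal $\xi_\sD$. This contributes
\[
\E\sum_{y\in\sD}\big(h+\beta(\xi_y-q)\big)-H(\xi_\sD\mid W)\ge h\,\E|\sD|-C(\log\beta)h\,\E\cJ-\ngl .
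\]
Here we used \eqref{eq:T1}, Lemma \ref{lem:clean} and $\hh(\pi)\le C\beta\pi(1-\pi)+\hh(q^2)$. Moreover $|\sD|\ge\sum\log_2(1+m)-C\cJ$.

Fix $b\in B_*\setminus\{0\}$. Cut every line parallel to $b$ after every $2J$ sites, with a uniformly random offset, and also where it enters or leaves $V$. We reveal the remaining defects segment by segment. The lines are taken in order of increasing $\chi_b$, and the segments of a line in order of time.

Let $x\in\sD$ belong to the current segment, and let $n_x$ be the number of sites of this segment which precede $x$ and are not in $\sD$. Given what has been revealed, $s_x$ is a known constant plus the sum of $\xi$ over these $n_x$ sites. Under the product law, therefore, $s_x=1$ with probability at least $\frac12(1-(1-2q)^{n_x})\ge\kappa qn_x$. Apply the entropy inequality with $F=-\1_{s_x=1}$. It shows that the segment contributes at least $\kappa qn_x-\Pb(s_x=1\mid W)$. Its contribution is also nonnegative, and it has at most $2J$ sites. So all segments together contribute at least
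\[
\frac1{2J}\,\E\sum_{x\in\sD}\big(\kappa qn_x-\1_{s_x=1}\big)\ge\kappa q^2\,\E\sum_{x\in\sD}n_x-Cq\,\E\cJ .
\]
A pair $(x-jb,x)$ counted in $\cL(m)$ lies in a single segment with probability at least $1/2$. Averaging over the offset and over $b$ gives \eqref{eq:second}.\qed

\section{Proof of Theorem \ref{thm:2}}

(i) For $c\ge c_K$ we have $Q^1_{A_n}(0)\ge\bar Q(c_K)>1/2$ for all $n$. Let $c<c_K$, and suppose that $Q^1_{A_{2n}}(0)>1/2$ at $c$. By monotonicity and Theorem \ref{thm:1}, the integrand in \eqref{eq:area2} is at least $1/4$ on $[c,c_K]$. Hence $\lps(c)\le C/(c_K-c)$.

For the lower bound, note that $c_K$ is not the left end of $\cI_0$, by \eqref{eq:end} and \eqref{eq:fL}. Let $c\in\cI_0$ with $c<c_K$. Then $\theta^0_L(c)\le\theta^0_L(c_K)\le40\delta$ for all $L$. By \eqref{eq:inc0} and \eqref{eq:inc1}, $|\partial_cf^a_L|\le\log2$. Together with \eqref{eq:fL}, this shows that \eqref{eq:slack} holds for $a=1$ whenever $L\ell\,(c_K-c)\le\beta^{-9}$. By induction on $L$, Proposition \ref{prop:contour} gives $c\in\cI_L$ for all such $L$. Therefore $\lps(c)\ge\kappa\beta^{-9}/(c_K-c)$ for $c$ close to $c_K$.

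(ii) From the definition of $g^0$ we have $S=f-\bar\eta$. So $S(c_K)\le2\beta^{-14}q$ by Corollary \ref{cor:Z}. The identity used for \eqref{eq:area} and dominated convergence give $S(c)=\int_c^1e(t)\,dt$, where $e(c)=H(\tau_0\mid P,\tau_{P\setminus0})$. The function $e$ is nonincreasing and satisfies $(1-Q)\log2\le e\le\hh(\frac{1-Q}2)$. The claim now follows from Theorem \ref{thm:1}.\qed

\section{Proof of Theorem \ref{thm:3}}

The argument is a version of that of Aizenman and Wehr \cite{AW}, based on \eqref{eq:area}. Fix $c\in(0,1)$ and suppose that $\Delta=\bar Q(c)-Q(c)>0$. Let
\[
X_n=\frac1{|A_n|}\sum_{x\in A_n}\big(M^1_{A_n,x}-M^0_{A_n,x}\big)^2 .
\]
This is a function of $\tau$ and $P\cap A_n$ which does not involve $c$.

By martingale convergence and monotonicity in the volume, $M^a_{A_n,x}$ is close in $L^2$ to its infinite volume limit $M^a_x$, uniformly over the sites $x$ far from $\partial A_n$. The measure $\mu$ is the unique Gibbs measure, so the field $(\tau,P)$ is ergodic. The field $(M^1_x-M^0_x)^2$ is translation covariant and has mean $\Delta$. Hence $X_n\to\Delta$ in probability at density $c$.

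Fix $t>0$ and let $|c'-c|\le t/n$. The likelihood ratio of $P\cap A_n$ at density $c'$ with respect to density $c$ has second moment
\[
\Big(1+\frac{(c'-c)^2}{c(1-c)}\Big)^{|A_n|}.
\]
Since $d=2$, this is bounded in $n$. By Cauchy--Schwarz, the probability at density $c'$ that $X_n\le\Delta/2$ tends to $0$, uniformly in such $c'$. Thus $\int_0^1\E X_n\,dc'\ge t\Delta/(2n)$ for large $n$. By \eqref{eq:area} the same integral is at most $C/n$. This is a contradiction for large $t$, so $Q=\bar Q$.

Finally, $Q$ is an increasing limit and $\bar Q$ a decreasing limit of continuous functions of $c$. Being equal, they are continuous.\qed

\appendix
\section{}

\subsection{Proof of Lemma \ref{lem:gasket}}
(a) We have $S_{r'}=B_*+2S_{r'/2}$, and the points of $B_*$ are distinct modulo $2$. Hence
\[
K_{r'}(v)=\frac1{|B_*|}\sum_{b,b'\in B_*:\ b'-b\equiv v\ (\mathrm{mod}\ 2)}K_{r'/2}\Big(\frac{v+b-b'}2\Big).
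\]
If $v\equiv0$, the right side is $K_{r'/2}(v/2)$. Otherwise the sum has at most $2$ terms for the tetrahedron and at most $4$ for the pyramid. By induction $K_{r'}(v)\le(4/5)^j$, where $j$ is the least number of nonzero terms in a representation $v=\sum_{i<k}2^iv_i$ with $v_i\in\{-1,0,1\}^3$. There are at most $(27k+1)^j$ vectors with such a representation, and $k\le C\beta$.

(b) The Fourier multiplier of $T$ is $\hat T(\vartheta)=\prod_{j<k}\hat B(2^j\vartheta)$, where $\hat B(\vartheta)=|B_*|^{-1}\sum_be^{2\pi i\vartheta\cdot b}$ and $\vartheta\in[-\frac12,\frac12]^3$. For every $b\in B_*\setminus\{0\}$,
\[
|\hat B(\vartheta)|\le\tfrac15\big(3+2|\cos\pi\vartheta\cdot b|\big).
\]
Let $\|\vartheta\|$ be the largest distance from $\vartheta\cdot b$ to $\Z$, over $b\in B_*$. Since $B_*$ contains a basis, $\|\vartheta\|\ge\kappa|\vartheta|$.

Suppose that $\|\vartheta\|\ge1/r$. Then for some $b$ and some $j\le k-2$ we have $t=|\cos(\pi2^j\vartheta\cdot b)|\le2^{-1/2}$. The factors $j$ and $j+1$ give
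\[
|\hat T(\vartheta)|\le\frac{(3+2t)(5-4t^2)}{25}\le\frac{15+25/12}{25},\qquad\text{so}\qquad|\hat T(\vartheta)|^2\le0.47 .
\]
If $\|\vartheta\|<1/r$, the factor $j=k-1$ gives $1-|\hat T(\vartheta)|^2\ge\kappa r^2|\vartheta|^2$.

Put $\cG=\sum Tu(1-Tu)=\sum u-\|Tu\|_2^2$. Let $u_0$ be the projection of $u$ on the frequencies with $\|\vartheta\|<1/r$. Since $\|u\|_2^2\le\sum u$, we have $\cG\ge0.53(\sum u-\|u_0\|_2^2)$. The function $u_0$ differs from its cell averages by at most $C(r_0/r)\|u\|_2$ in $\ell^2$. Hence
\[
\|u_0\|_2^2=\langle u,u_0\rangle\le\langle m,u_0\rangle+C(r_0/r)|V| ,
\]
and so $\|u_0\|_2^2\le\|m\|_2^2+C(r_0/r)|V|$. This gives
\begin{equation}\label{eq:gain}
\cG\ge0.53\sum m(1-m)-C(r_0/r)|V| .
\end{equation}
Next, $1-|\hat T(\vartheta)|^2\ge\kappa\min(1,r^2|\vartheta|^2)$ for all $\vartheta$. For $|v|\le2r$ it follows that
\[
\sum_xu(x)(1-u(x+v))=\sum u-\|u\|_2^2+\tfrac12\|u-u(\cdot+v)\|_2^2\le C\cG .
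\]
Replacing $u$ by $m$ changes the left side by at most $2\|u-m\|_1\le4\sum m(1-m)$. By \eqref{eq:gain}, $\cJ\le C\cG+C(r_0/r)|V|$. A convex combination of this bound and \eqref{eq:gain} proves (b).\qed

\subsection{Nearly additive set functions}

\begin{lemma}\label{lem:linear}
Let $g$ be a translation invariant supermodular function on the finite subsets of $\Z^3$, with $g(\emptyset)=0$. Let $\L$ be a cube. Suppose that $g(A\cup A')\le g(A)+g(A')+\theta|\partial A|$ for all disjoint $A,A'\subset\L$. Then, for all $A\subset\L$,
\[
\Big|g(A)-\frac{|A|}{|\L|}g(\L)\Big|\le2\theta|\partial A| .
\]
\end{lemma}

\begin{proof}
Let $A_x=(A+x)\cap\L$ and $\Xi=\sum_{x\in\Z^3}g(A_x)$. Note that
\[
\sum_x|\partial A_x|\le|\L||\partial A|+|A||\partial\L|\le2|\L||\partial A| .
\]
Each point of $\L$ lies in exactly $|A|$ of the sets $A_x$. Apply Shearer's inequality to the submodular functions $-g$ and $B\mapsto g(\L)-g(\L\setminus B)$. It gives
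\[
\Xi\le|A|g(\L)\le\sum_x\big(g(\L)-g(\L\setminus A_x)\big)\le\Xi+2\theta|\L||\partial A| .
\]
On the other hand $g(A_x)=g(A\cap(\L-x))$, and the cubes $\L-x$ form $|\L|$ tilings of $\Z^3$. Cutting $A$ along each tiling gives $\Xi\le|\L|g(A)\le\Xi+2\theta|\L||\partial A|$. The two chains of inequalities prove the claim.
\end{proof}

\subsection{Coarse graining}
The next lemma is the argument of \cite{FFS}, in the form needed here. We fix a shift of the grid and work on the lattice of shifted blocks. Let $\mathfrak A_n$ be the family of finite sets $A$ whose boundary lies within distance $C$ of a set $\gamma$ with the following properties: $\gamma$ has $n$ blocks, is connected by jumps of length at most $7$, and is within distance $Cn$ of a given block.

\begin{lemma}\label{lem:chain}
Let $G$ be a function of $\omega$ which changes by at most $C\beta$ when one bit is changed. With probability at least $1-\exp(-\kappa q^{-1/2}n^{1/3})$, for all $A\in\mathfrak A_n$,
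\[
\big|\E[G\mid\omega_A]-\E G\big|\le\varepsilon_n,\qquad\big|\E[G\mid\omega_{A^c}]-G\big|\le\varepsilon_n .
\]
\end{lemma}

\begin{proof}
Let $A^{(j)}$ be the union of the dyadic cubes of side $2^j$ at least half of which belongs to $A$. Then $A^{(0)}=A$. Since $|\partial A|\le Cn$ and $|A|\le Cn^{3/2}$, the set $A^{(j)}$ is empty for $4^j>Cn$.

Consider a cube of side $2^{j+1}$ on which $A^{(j)}$ and $A^{(j+1)}$ differ, or a pair of adjacent cubes of side $2^j$ of which exactly one is in $A^{(j)}$. By the isoperimetric inequality each of these contains at least $\kappa4^j$ edges of $\partial A$. Hence $|A^{(j)}\triangle A^{(j+1)}|\le C2^jn$, and the boundary of $A^{(j)}$ consists of at most $Cn4^{-j}$ faces of dyadic cubes. List these faces along a tour of $\gamma$, starting from the given block. The sum of the distances between consecutive faces is at most $Cn$. Therefore, for $4^j\le Cn$, the pair $(A^{(j)},A^{(j+1)})$ takes at most $\exp(C(j+1)n4^{-j})$ values as $A$ ranges over $\mathfrak A_n$.

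Suppose that $B\subset B'$ differ by at most $N$ blocks. Given $\omega_B$, the difference $\E[G|\omega_{B'}]-\E[G|\omega_B]$ is a centred function of at most $2N\ell^3$ bits. By bounded differences its absolute value exceeds $C\beta(N\ell^3t)^{1/2}$ with probability at most $2e^{-t}$. Two arbitrary sets are compared through their intersection. We apply this to the pairs $(A^{(j)},A^{(j+1)})$ and to their complements, with $N=C2^jn$ and
\[
t=t_j=q^{-1/2}\,n\,2^{-4j/3}\ge\kappa q^{-1/2}n^{1/3}.
\]
The number of pairs at level $j$ is at most $e^{t_j/2}$, so the total failure probability is as claimed. The sum of the thresholds over $j$ is at most $C\beta\ell^{3/2}q^{-1/4}n\sum_j2^{-j/6}\le\varepsilon_n$.
\end{proof}

\end{document}
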